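\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\HH}{\mathrm{H}}

\title[Surfaces below the Castelnuovo line]{Surfaces below the Castelnuovo line:\\ Branch curves, Torelli, and good reduction}
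\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G35 (14J29, 14G05, 14H51, 14C34)}

\begin{document}

\begin{abstract}
We prove the Shafarevich conjecture for canonically polarised surfaces with $c_1^2<3\chi-10$: over a number field, only finitely many such surfaces have given Chern numbers and good reduction outside a given finite set of places. We also prove it for all double covers of ruled surfaces with $c_1^2\leq 4\chi-9\sqrt{\chi}-8$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a number field and $S$ a finite set of finite places of $K$. Faltings \cite{Fal83}, confirming a conjecture of Shafarevich, showed that in each genus $g\geq 2$ only finitely many curves over $K$ have good reduction outside $S$. The same is expected in higher dimension for varieties with ample canonical bundle, where it is the prediction of the Lang--Vojta conjecture for their moduli spaces (see \cite{Jav} and \cite[\S1]{KM23}). For surfaces the statement is as follows.

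\begin{conjecture}[Shafarevich conjecture for canonically polarised surfaces]\label{conj}
For all integers $c_1^2$ and $\chi$, there are only finitely many $K$-isomorphism classes of canonically polarised surfaces $X$ over $K$ with $K_X^2=c_1^2$, with $\chi(\OO_X)=\chi$, and with good reduction outside $S$.
\end{conjecture}

\emph{Good reduction} at a place means that there is a smooth projective model with relatively ample canonical bundle (Definition \ref{def:good}). Analogues of Conjecture \ref{conj} are known for del Pezzo, K3 and Enriques surfaces \cite{Sch,And,She,Tak}. In general type, finiteness has been established for certain classes defined by a geometric structure, including:
\begin{itemize}
\item Surfaces smoothly fibred in hyperbolic curves over a hyperbolic curve \cite{Jav,NT}.
\item Sextic surfaces in $\PP^3$ \cite{JL18}.
\item Double covers of $\PP^2$ with smooth branch curve, and double covers of abelian surfaces \cite{JLM}.
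\item Hypersurfaces in abelian varieties, and large classes of varieties with globally generated cotangent bundle \cite{LS,KM23,KM25}.
\end{itemize}
We prove Conjecture \ref{conj} in the whole region below the Castelnuovo line.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds whenever $c_1^2<3\chi-10$.
\end{theorem}

Every pair of integers with $2\chi-6\leq c_1^2<3\chi-10$ occurs for some minimal surface of general type \cite{Per}. To our knowledge, Theorem \ref{thm:main} is the first result on Conjecture \ref{conj} which covers a two-dimensional region of invariants. It applies for example to the Horikawa surfaces \cite{Hor} with $\chi\geq5$, which are simply connected and have arbitrarily large geometric genus.

By a theorem of Beauville, a surface below the Castelnuovo line has an involution with ruled quotient. For surfaces having such an involution we can treat every slope $c_1^2/\chi<4$, once $\chi$ is large.

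\begin{theorem}\label{thm:slope}
Fix $c_1^2$ and $\chi$. Up to $K$-isomorphism, only finitely many surfaces $X$ as in Conjecture \ref{conj} satisfy one of the following.
\begin{enumerate}
\item $X_{\Qbar}$ has an involution with rational quotient, and $c_1^2\leq 4\chi-9\sqrt\chi-8$.
\item $X_{\Qbar}$ has an involution with irrational ruled quotient, and $c_1^2<4\chi$.
\end{enumerate}
\end{theorem}

We now describe the proofs. The fixed curve of the involution has good reduction, so Faltings's theorem applies to its components. This passage from a double cover to its branch curve was used by Javanpeykar, Loughran and Mathur \cite[Thm.~1.4]{JLM} for smooth branch curves in $\PP^2$, and theirs is the closest earlier result. In their setting the base is rigid and the curve determines its plane embedding. In ours the base is a blow-up of a ruled surface, with unbounded Picard number and with moduli of its own. No Shafarevich theorem holds for such bases, as any blow-up of $\PP^2$ in rational points has a smooth model at every place. The branch curve may moreover have rational components, and the involution may have isolated fixed points.

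We recover the surface from a single component $C$ of the branch curve, namely the one with positive self-intersection. This takes two steps. The first is arithmetic. The components of the fibres of a ruling cut out rational divisors of small degree on $C$. Faltings's theorem on subvarieties of abelian varieties, together with an argument of Smith and Vogt \cite{SV}, then leaves finitely many possibilities for the restriction of the ruling to $C$, and for the fibres in which $C$ meets more than one component. The second step is geometric: these data determine the surface up to finite ambiguity (Theorem \ref{thm:torelli}). To prove this we apply the unit equation to cross-ratios, as in the classical finiteness theorems for binary forms \cite{BM}, but over the function field of the base of the ruling.

Conjecture \ref{conj} remains open in general. Our method needs an involution, and the line $c_1^2=3\chi-10$ already contains the quintic surfaces, a general one of which has none.

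\subsection*{Outline of the paper}
Section \ref{sec:geometry} introduces a class of involutions which we call admissible, shows that it contains those of Theorems \ref{thm:main} and \ref{thm:slope}, and studies linear series on $C$. The Torelli theorem is proved in Section \ref{sec:torelli}. Section \ref{sec:good} deals with twists and fields of definition. In Section \ref{sec:shaf} we prove finiteness for surfaces with an admissible involution (Theorem \ref{thm:general}) and deduce the results above.

\begin{con}
Number fields are subfields of $\Qbar\subset\CC$. In Sections \ref{sec:geometry} and \ref{sec:torelli} all varieties are over $\Qbar$. A \emph{canonically polarised surface} is a smooth projective geometrically connected surface with ample canonical bundle.

\emph{Ruled} means birationally ruled, so that rational surfaces are ruled. A \emph{ruling} is a morphism to a smooth projective curve with general fibre $\PP^1$, and a \emph{fibre class} is the class of a fibre of a ruling. A \emph{line class} is the pull-back of a line under a birational morphism to $\PP^2$. We write $\equiv$ for numerical equivalence. For a curve $C$, the locus of effective classes in $\Pic^e C$ is denoted by $W_e(C)$.
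\end{con}

\section{The geometry of double covers of ruled surfaces}\label{sec:geometry}
This section collects the numerical and Brill--Noether theoretic properties of branch curves that the arithmetic arguments will use.

\subsection{Involutions}\label{sec:inv}
\subsubsection{Definitions}
Let $X$ be a canonically polarised surface, let $\chi=\chi(\OO_X)$, and let $\sigma$ be an involution of $X$ with $k$ isolated fixed points. Let $\widetilde X$ be the blow-up of these points. Then $Y=\widetilde X/\sigma$ is a smooth surface, which we always assume to be ruled. We put $q=h^1(\OO_Y)$. The branch divisor of $\widetilde X\to Y$ is a disjoint union
$$B+\Theta_1+\dots+\Theta_k\sim 2L,$$
where $B$ is smooth and isomorphic to the fixed curve of $\sigma$, and the $\Theta_j$ are $(-2)$-curves. Set
$$D=2K_Y+B,\qquad u=-K_Y\cdot D,\qquad s=4\chi-K_X^2+8(q-1).$$
The classes $D$ and $2K_X$ have the same pull-back to $\widetilde X$. Hence $D$ is nef, $D^2=2K_X^2$, and the $\Theta_j$ are the only irreducible curves orthogonal to $D$. The formula $\chi=2(1-q)+L\cdot(K_Y+L)/2$ \cite[\S V.22]{BHPV} gives $B\cdot D=8\chi+16(q-1)+2k$. As $2u=B\cdot D-D^2$, we obtain
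\begin{equation}\label{eq:u}
u=s+k.
\end{equation}

\begin{definition}\label{def:adm}
The involution $\sigma$ is \emph{admissible} if one of the following holds.
\begin{enumerate}
\item $Y$ is irrational and $B^2>0$.
\item $Y$ is rational, and there is a fibre class or line class $A$ on $Y$ such that $a=B\cdot A$ satisfies
\begin{equation}\label{eq:adm}
B^2>\max\{9a,\ (a+2)^2/2\}.
\end{equation}
\end{enumerate}
\end{definition}

\subsubsection{The main component}\label{sec:maincomp}
Suppose that $B^2>0$. By the Hodge index theorem, exactly one component $C$ of $B$ has positive self-intersection, and $C^2\geq B^2$. We call $C$ the \emph{main component}. Its genus is at least $2$, by adjunction on $X$.

On any smooth projective surface, only finitely many irreducible curves are disjoint from a given curve of positive self-intersection. Indeed, their classes lie in a negative definite space and meet one another non-negatively, so they are linearly independent.

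The pairs $(X,\sigma)$ with given $K_X^2$ form a bounded family, since $5K_X$ is very ample and $\chi$ is bounded by Noether's inequality. The following are therefore bounded in terms of $K_X^2$: the order of $\Aut X$, the Picard number $\rho(Y)$, the genus and self-intersection of $C$, and, when $q\geq1$, the degree of $C$ over the base of the unique ruling.

\begin{lemma}\label{lem:degree}
If $B^2>0$ and $F$ is a fibre class, then $C\cdot F\geq3$.
\end{lemma}
\begin{proof}
Put $B'=B-C$, $m=C\cdot F$ and $m'=B'\cdot F$. Then $m>0$ and $m+m'=D\cdot F+4\geq5$. The class $m'C-mB'$ is orthogonal to $F$, so $m'^2C^2+m^2B'^2\leq0$. Thus $0<B^2\leq(1-m'^2/m^2)C^2$, which gives $m>m'$.
\end{proof}

\subsection{Admissibility}
We bound $B^2$ from below by choosing a minimal model of $Y$ adapted to $D$.

\begin{lemma}\label{lem:mmp}
There are a rational number $t>0$ and a composition of $n\geq0$ blow-ups $\mu:Y\to Y_0$, with total transforms $E_1,\dots,E_n$ of the exceptional curves, such that $d_i=D\cdot E_i$ satisfies $1\leq d_i\leq t$ and one of the following holds.
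\begin{enumerate}
\item[(P)] $Y_0=\PP^2$ and $\mu_*D\equiv-tK_{Y_0}$.
\item[(R)] $Y_0$ is a $\PP^1$-bundle with fibre $F$, and $\mu_*D\equiv-tK_{Y_0}+cF$ with $c\geq0$.
\end{enumerate}
If $n>0$, then the largest $d_i$ is attained by the curve contracted last.
\end{lemma}
\begin{proof}
Let $\tau$ be the minimum of $(D\cdot R)/(-K_Y\cdot R)$ over the extremal rational curves $R$. It exists because the denominators lie in $\{1,2,3\}$, and it is positive because $K_Y\cdot\Theta_j=0$. By the cone theorem $D+\tau K_Y$ is nef. If the minimum is attained by a $(-1)$-curve $R$, then $D\cdot R=\tau$ and we contract $R$. The push-forwards of $D$ and $D+\tau K_Y$ are nef, so we may repeat the process, and $\tau$ does not decrease. We stop when the minimum is attained by a line in $\PP^2$ or by a fibre of a $\PP^1$-bundle, and let $t$ be the last value of $\tau$.
\end{proof}

Omitting the term $cF$ in case (P), we have
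\begin{equation}\label{eq:adjoint}
D+tK_Y\equiv cF+\sum(t-d_i)E_i,\qquad\text{and hence}\qquad D^2\geq tu.
\end{equation}
In case (P) we compute
\begin{equation}\label{eq:P}
D^2=9t^2-\sum d_i^2,\qquad u=9t-\sum d_i,\qquad B^2=9(t+2)^2-\sum(d_i+2)^2.
\end{equation}
In case (R) we have $D\cdot F=2t$, $B\cdot F=2t+4$ and
\begin{equation}\label{eq:R}
\begin{gathered}
D^2=8t^2(1-q)+4tc-\sum d_i^2,\qquad u=8t(1-q)+2c-\sum d_i,\\
B^2=8(t+2)^2(1-q)+4c(t+2)-\sum(d_i+2)^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:vertical}
In case {\rm(R)}, suppose that $q\geq1$ or $c>0$. Then $t$ is an integer and
$$B^2\geq(2t+4)s+8(t^2-4)(q-1).$$
\end{lemma}
\begin{proof}
Each $\Theta_j$ lies in a fibre. This is clear if $q\geq1$. If $c>0$, it holds because $D+tK_Y$ is orthogonal to $\Theta_j$, whereas by \eqref{eq:adjoint} it is positive on horizontal curves. As $D+\sum\Theta_j\sim2(K_Y+L)$, it follows that $2t=D\cdot F$ is even.

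A vertical $(-2)$-curve has class $xF+\sum x_iE_i$ with $\sum x_i^2=2$, so it has non-zero intersection number with exactly two of the $E_i$. Since $d_i$ and $E_i\cdot\sum\Theta_j$ have the same parity, at most $2k$ of the $d_i$ are odd. From \eqref{eq:R} we get
$$B^2=(2t+4)u+8(t^2-4)(q-1)+\sum\bigl(d_i(2t-d_i)-4\bigr).$$
A term of the last sum is at least $-3$, and is non-negative if $d_i$ is even. The sum is therefore at least $-6k$, and we conclude by \eqref{eq:u}.
\end{proof}

\begin{proposition}\label{prop:adm}
The involution $\sigma$ is admissible in each of the following cases.
\begin{enumerate}
\item $Y$ is irrational and $K_X^2<4\chi$.
\item $Y$ is rational and $K_X^2\leq4\chi-9\sqrt\chi-8$.
\item $Y$ is rational and $K_X^2<3\chi-10$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1) we have $s>8(q-1)\geq0$, so Lemma \ref{lem:vertical} gives $B^2>8t(t+2)(q-1)\geq0$.

In (2) we have $s>0$ and $s^2\geq81\chi>10D^2\geq10ts$. Thus $u\geq s>10t$. By \eqref{eq:P} and \eqref{eq:R} we are in case (R) with $c>0$. Lemma \ref{lem:vertical} now gives $B^2\geq12t^2+40t+32$, which implies \eqref{eq:adm} for $a=2t+4$.

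In (3) we have $K_X^2\leq3\chi-11$, so $\chi\geq4$, $s\geq\chi+3\geq7$ and
\begin{equation}\label{eq:40}
6u-D^2=24\chi-8K_X^2-48+6k\geq40.
\end{equation}
In particular $t<6$, by \eqref{eq:adjoint}. Consider the function
$$\kappa(x)=\frac{(x+2)^2}{x(6-x)}\geq\frac{(x+2)^2}{9}\qquad(0<x<6).$$
It is increasing for $x\geq6/5$, and $\kappa(1)<\kappa(3/2)$. So if $t\geq3/2$, then $(d_i+2)^2\leq\kappa(t)\,d_i(6-d_i)$ for all $i$.

\emph{Case {\rm(R)}.} Take $A=F$, so that $a=2t+4$. By \eqref{eq:R} and \eqref{eq:40},
\begin{equation}\label{eq:budget}
\sum d_i(6-d_i)\leq8t(6-t)+4c(3-t)-40.
\end{equation}
If $t\geq3/2$, we deduce that
$$B^2\geq40\kappa(t)+4c\bigl(t+2-(3-t)\kappa(t)\bigr)\geq40\kappa(t),$$
the bracket being non-negative for $t\geq 6/5$. Now $40\kappa(t)>9a$ because $18t^2-68t+80>0$. Also $40\kappa(t)\geq\frac{40}9(t+2)^2>2(t+3)^2$. This proves \eqref{eq:adm}.

If $t<3/2$, then $t\in\{1/2,1\}$. When $c>0$, Lemma \ref{lem:vertical} gives $t=1$ and $B^2\geq6s+24\geq66$. When $c=0$, inequality \eqref{eq:budget} gives $t=1$ and $n=0$, so $B^2=72$. In both cases $a=6$ and \eqref{eq:adm} holds.

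\emph{Case {\rm(P)}.} Here $3t$ is an integer, and \eqref{eq:P} and \eqref{eq:40} give
$$0\leq\sum d_i(6-d_i)\leq9t(6-t)-40.$$
In particular $t\geq1$. If $n=0$, then $k=0$ and $B$ is a plane curve of even degree $a=3t+6$. Hence $a\geq10$, and $B^2=a^2$ satisfies \eqref{eq:adm}.

If $n>0$, let $d=\max d_i$. The curve contracted last maps to a point of $\PP^2$, and we let $A$ be the fibre class given by the lines through this point. Then $a=3t+4-d$ and
$$B^2\geq9(t+2)^2-\kappa(d)\bigl(9t(6-t)-40\bigr).$$
For $t\geq3/2$ this implies $B^2\geq40\kappa(t)\geq\frac{40}9(t+2)^2$. We find that
$$B^2-9a\geq\begin{cases}
\frac95(14t^2-49t+45)&\text{if }d=1,\\
27t^2-99t+98&\text{if }d=2,\\
\frac{40}9(t+2)^2-27t-9&\text{if }d\geq3.
\end{cases}$$
All three quadratics have negative discriminant, so $B^2>9a$. If $t<3/2$, then $a\in\{6,7\}$ and this suffices for \eqref{eq:adm}. If $3/2\leq t<6$, then we also have $B^2\geq\frac{40}9(t+2)^2>\frac12(3t+5)^2\geq\frac12(a+2)^2$.
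\end{proof}

\subsection{Linear series on the main component}
The next two lemmas are due to Reider and to Smith--Vogt respectively; see \cite[Prop.~2.5, Thm.~2.9]{SV}, and \cite{AH,DK} for the origins of the second. They are stated in \cite{SV} for ample curves. Our curve is only nef and big, so we reproduce the arguments in that setting.

\begin{lemma}\label{lem:reider}
Let $C$ be a smooth irreducible curve on a smooth projective surface $Y$. Let $s_0,s_1$ be sections generating a line bundle $\mathcal L$ on $C$ of degree $e$, where $0<4e<C^2$. Then there are a divisor $M$ on $Y$, sections $w_0,w_1\in\HH^0(Y,M)$ with finitely many common zeros, and a non-zero section $h$ of $\OO_C(M)\otimes\mathcal L^{-1}$, such that $w_i|_C=hs_i$. Moreover $M\cdot C<C^2/2$, and $M\cdot C<x$ for every $x$ with $x-x^2/C^2>e$.
\end{lemma}
\begin{proof}
The kernel $\mathcal E$ of $(s_1,-s_0):\OO_Y^2\to\mathcal L$ is locally free of rank $2$, with $c_1=-C$ and $c_2=e$. As $c_1^2>4c_2$, Bogomolov's theorem \cite[\S IV.10]{BHPV} provides an exact sequence
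$$0\to\OO_Y(-M)\to\mathcal E\to\mathcal I\otimes\OO_Y(M-C)\to0,$$
where $\mathcal I$ is an ideal of finite colength and $C-2M$ lies in the open positive cone. Hence $M\cdot C<C^2/2$ and $M\cdot C-M^2\leq e$.

Let $w_0,w_1$ define the map $\OO_Y(-M)\to\OO_Y^2$. They have finitely many common zeros outside $C$. They do not both vanish on $C$, since $C$ is nef and $(M-C)\cdot C<0$. On $C$ we have $w_0s_1=w_1s_0$, which gives $h$.

By the Hodge index theorem, $y=M\cdot C$ satisfies $y-y^2/C^2\leq e$. The last assertion follows, as this function of $y$ is increasing for $y\leq C^2/2$.
\end{proof}

\begin{lemma}\label{lem:SV}
Let $C$ be a smooth irreducible curve on a smooth projective rational surface $Y$, and let $0<9e<C^2$. Then $W_e(C)$ contains no translate of a non-zero abelian subvariety.
\end{lemma}
\begin{proof}
We may work over $\CC$. Suppose that $V\subset W_e(C)$ is such a translate, with $e$ minimal. Let $\mathcal L\in V+V$, so that $\mathcal L-v\in V$ for all $v\in V$. If $p$ were a base point of $\mathcal L$, then $p+W_{e-1}(C)$ would contain $v$ or $\mathcal L-v$ for every $v$. It would then contain $V$, contrary to minimality. So $\mathcal L$ is generated by two sections.

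Lemma \ref{lem:reider}, applied in degree $2e$ with $x=3e$, gives $M\in\Pic Y$ such that $M|_C-\mathcal L$ is effective of degree $e'<e$. Effectivity is a closed condition on $\mathcal L$, and $\Pic Y$ is countable. Hence a single $M$ works for all $\mathcal L\in V+V$. Then $W_{e'}(C)$ contains a translate of $V$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:complete}
Let $\sigma$ be admissible with $Y$ rational, and let $C$ be the main component. Then there is a fibre class or line class $A$ such that $C^2>9\,C\cdot A$ and the restriction $\HH^0(Y,A)\to\HH^0(C,A|_C)$ is an isomorphism.
\end{proposition}
\begin{proof}
Let $A$ be any fibre class or line class such that $a=C\cdot A$ satisfies $C^2>\max\{9a,(a+2)^2/2\}$. The class in Definition \ref{def:adm} is one. Restriction is injective, as $(A-C)\cdot C<0$. Suppose that it is not surjective. We will show that $A$ is then a fibre class, and that there is a line class of the same degree $a$ on $C$. That line class then has the required properties.

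Choose general sections $s_0\in\HH^0(Y,A)$ and $s_1\in\HH^0(C,A|_C)$. Apply Lemma \ref{lem:reider} to $s_0|_C$ and $s_1$, with $x=a+2$. The resulting divisor $M$ is nef and $M\cdot C\leq a+1$. By the Hodge index theorem,
$$M^2\leq\frac{(M\cdot C)^2}{C^2}<2,\qquad M\cdot A\leq\frac{2(M\cdot C)(A\cdot C)}{C^2}<a.$$
The zero locus of $s_0$ is irreducible, and $w_0$ vanishes at the $a$ points where it meets $C$. So $w_0=ws_0$ for some $w\in\HH^0(Y,M-A)$, and $w|_C=h$. In particular $M^2\geq M\cdot A\geq A^2$. Since $s_1$ does not extend to $Y$, the space
$$U=w\cdot\HH^0(Y,A)+\Qbar\,w_1\subset\HH^0(Y,M)$$
has dimension $A^2+3$.

If $M\cdot A=0$, then $A$ is a fibre class and $M\sim jA$ with $j\geq2$. This contradicts $M\cdot C\leq a+1$, since $a\geq3$ by Lemma \ref{lem:degree}. Hence $M^2=M\cdot A=1$. If $A^2=1$, then $M\sim A$ by the Hodge index theorem, which contradicts $\dim U=4$. So $A$ is a fibre class.

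The pencil spanned by $w_0,w_1$ has no fixed component and $M^2=1$, so its general member is irreducible. This member is a section of the ruling, hence a smooth rational curve of self-intersection $1$. Therefore $M$ is a line class and $U=\HH^0(Y,M)$. On $C$, every element of $U$ is divisible by $h$. As $|M|$ has no base points, $h$ has no zeros, and so $M\cdot C=a$.
\end{proof}

\section{A Torelli theorem}\label{sec:torelli}
We now show how to recover $X$ from data on the main component. Fix a smooth projective curve $C$ and an integer $\rho$. A \emph{$C$-surface} is a pair $(X,\sigma)$ as in Section \ref{sec:inv}, with $B^2>0$ and $\rho(Y)\leq\rho$, together with an identification of its main component with $C$.

\subsection{Recovering the double cover}
\begin{lemma}\label{lem:recover}
Fix a smooth projective surface $P$, a morphism $\nu:C\to P$ and a finite set $\Sigma\subset C$. Consider the $C$-surfaces for which $\nu$ extends to a birational morphism $Y\to P$ whose exceptional locus meets $C$ only in $\Sigma$. The surfaces $X$ which arise form finitely many isomorphism classes.
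\end{lemma}
\begin{proof}
Factor the morphism as $Y\to Y_1\to P$. Here $Y_1\to P$ is a sequence of blow-ups of points on the successive strict transforms of $\nu(C)$, and $Y\to Y_1$ is an isomorphism over a neighbourhood of the last strict transform. There are at most $\rho$ centres, each the image of a point of $\Sigma$. So there are finitely many possibilities for the pair $(Y_1,C)$, and we fix one.

We have $C^2>0$ on $Y_1$. Let $V\subset Y_1$ be the complement of $C$ and of the finitely many irreducible curves disjoint from $C$. The other components of the branch divisor on $Y$ are disjoint from $C$, so $\Qbar(X)$ is the function field of an \'etale double cover of $V$. There are finitely many such covers, and a canonically polarised surface is determined by its function field.
\end{proof}

\subsection{Constant configurations}
The following lemma excludes the one situation in which the unit equation gives no information.

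\begin{lemma}\label{lem:isotrivial}
Let $Z'\to Z$ be a Galois cover of smooth projective curves with non-cyclic group $G$, and let $G$ act faithfully on $\PP^1$. Let $Y\to Z$ be a ruling of a smooth projective surface which is birational over $Z$ to $Q=(Z'\times\PP^1)/G$. For $\lambda\in\PP^1$, let $C_\lambda\subset Y$ be the curve corresponding to $Z'\times\{\lambda\}$. If $\lambda_0$ has trivial stabiliser and $C_{\lambda_0}$ is smooth, then $C_{\lambda_0}^2\leq0$.
\end{lemma}
\begin{proof}
By Section \ref{sec:maincomp}, it is enough to show that a general $C_\lambda$ is disjoint from $C_{\lambda_0}$. These curves are disjoint in $Q$, and $Q$ and $Y$ are isomorphic over a dense open subset of $Z$. It therefore suffices to treat one fibre at a time.

Let $z\in Z$, and let $H\subset G$ be the inertia group at a point $z'$ over $z$. It is cyclic, of order $r\leq|G|/2$. The fibre of $Q$ over $z$ is $rE$, where $E=\PP^1/H$. If the centre of $E$ on $Y$ is a curve, then a general $C_\lambda$ meets the fibre of $Y$ only in general points of that curve, and we are done.

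Suppose instead that the centre is a point $y$. Blow up the successive centres of $E$ until it appears as a curve on a surface $Y'$. As the last exceptional curve, $E$ meets the rest of its fibre in at most two points, which we call \emph{special}. If $e\in E$ is not special, then any horizontal branch through $e$ on $Q$ also passes through $e$ on $Y'$, and hence through $y$ on $Y$. To see this, take a common resolution of $Q$ and $Y'$. Its fibre is a tree, and the part attached to $E$ at $e$ is contracted to $e$ on both surfaces.

The curve $C_{\lambda_0}$ has $|G|/r$ branches over $z$, and they meet $E\subset Q$ in distinct points. If $r=1$, then at least $|G|-2\geq2$ of these points are not special. If $r>1$, let $\xi$ be either of the two fixed points of $H$ in $\PP^1$. The germ of $Z'\times\{\xi\}$ at $z'$ gives a branch of degree $1$ over $Z$. On the smooth surface $Y'$ this branch cannot meet $E$, which has multiplicity $r$. So the special points are the images of the two fixed points of $H$, and none of the $|G|/r\geq2$ branches of $C_{\lambda_0}$ meets them.

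In both cases two branches of $C_{\lambda_0}$ pass through $y$, which contradicts smoothness.
\end{proof}

\subsection{The Torelli theorem for rulings}
\begin{theorem}\label{thm:torelli}
Fix a finite morphism $\varphi:C\to Z$ of smooth projective curves, and a finite set $T\subset Z$ containing its branch points. Consider the $C$-surfaces for which $\varphi$ extends to a ruling $Y\to Z$ such that, for each $z\notin T$, the curve $C$ meets only one component of the fibre over $z$. The surfaces $X$ which arise form finitely many isomorphism classes.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:degree} we may assume that $m=\deg\varphi\geq3$.

\emph{Step 1: Choice of a model.} Among the birational $Z$-morphisms from $Y$ to a $\PP^1$-bundle $P$, choose one for which the image of the induced map $\nu:C\to P$ has least arithmetic genus. Then
\begin{equation}\label{eq:mult}
\text{every point of $\nu(C)$ has multiplicity at most $m/2$.}
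\end{equation}
Indeed, a point of multiplicity $r>m/2$ is singular, so $Y$ dominates its blow-up, and hence the elementary transform of $P$ at that point. This transformation changes the arithmetic genus by $\binom{m-r}2-\binom r2<0$.

For $z\notin T$, the fibre component which meets $C$ does so in $m$ distinct points. By \eqref{eq:mult} it is not contracted. So the exceptional locus of $Y\to P$ meets $C$ only in $\varphi^{-1}(T)$, and $\nu(C)$ is \'etale over $Z\setminus T$. By Lemma \ref{lem:recover}, it remains to show that there are finitely many pairs $(P,\nu)$.

\emph{Step 2: The generic fibre.} Let $Z'\to Z$ be the Galois closure of $\varphi$, with group $G$, and let $Z'_0$ be the inverse image of $Z\setminus T$. Number the $m$ embeddings of $\Qbar(C)$ into $\Qbar(Z')$ over $\Qbar(Z)$. A coordinate on the generic fibre of $P$ restricts to a function on $C$ with distinct conjugates $x_1,\dots,x_m\in\Qbar(Z')$. Let $\gamma\in\PGL_2(\Qbar(Z'))$ send $x_1,x_2,x_3$ to $0,1,\infty$, and put $y_i=\gamma(x_i)$.

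The tuple $(y_i)$ determines the generic fibre of $(P,\nu)$ up to isomorphism. This is because a M\"obius transformation matching two such tuples $(x_i)$ is unique, hence $G$-invariant. We claim that there are finitely many tuples $(y_i)$.

By Step 1, the cross-ratio of any four of the $x_i$ is a morphism $Z_0'\to\PP^1\setminus\{0,1,\infty\}$. There are finitely many non-constant such morphisms; this is the finiteness theorem for the unit equation over function fields \cite{Mas}. So the non-constant $y_i$ lie in a finite set. If $y_j$ is non-constant and $y_i$ is constant with $i\geq4$, then $y_i/y_j$ is a non-constant cross-ratio, so $y_i$ also lies in a finite set.

It remains to consider tuples in which every $y_i$ is constant. For $g\in G$, the transformation $\gamma\circ g(\gamma)^{-1}$ sends $y_i$ to $y_{g(i)}$, so it lies in $\PGL_2(\Qbar)$. This defines a faithful action of $G$ on $\PP^1$ with $\{y_i\}$ as an orbit. Moreover $Y$ is birational over $Z$ to $(Z'\times\PP^1)/G$, with $C$ corresponding to $Z'\times\{y_1\}$. As $C^2>0$, Lemma \ref{lem:isotrivial} shows that the orbit is not free or that $G$ is cyclic. Now $G$ has finitely many faithful actions on $\PP^1$ up to conjugacy. Each has finitely many non-free orbits, and the free orbits of a cyclic group are projectively equivalent. The claim follows.

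\emph{Step 3: The remaining fibres.} Fix a pair $(P,\nu)$. Let $(P',\nu')$ be another, with the same generic fibre and satisfying \eqref{eq:mult}. Over each point of $Z$ where they differ, $P'$ is obtained from $P$ by a chain of elementary transformations, none inverse to the preceding one. The centres $p_1,\dots,p_\ell$ of the chain are successively infinitely near points of $P$. So the multiplicities $r_i$ of the strict transforms of $\nu(C)$ at $p_i$ satisfy $r_1\geq\dots\geq r_\ell$. The last transformation creates a point of multiplicity $m-r_\ell$ on $\nu'(C)$, whence $r_\ell\geq m/2>1$. Thus every $p_i$ is a singular point of $\nu(C)$, possibly infinitely near. There are finitely many of these, and therefore finitely many $(P',\nu')$.
\end{proof}

\section{Good reduction of canonically polarised surfaces}\label{sec:good}
From now on $K$ is a number field and $S$ is a finite set of finite places of $K$. The purpose of this section is to pass to one finite extension of $K$ over which all the constructions above are defined.

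\subsection{Finiteness theorems}
We use the Hermite--Minkowski theorem, by which $K$ has finitely many extensions of bounded degree unramified outside $S$, and the following results.

\begin{theorem}[Faltings \cite{Fal83,Fal91}]\label{thm:faltings}\
\begin{enumerate}
\item For each $g\geq2$, there are finitely many $K$-isomorphism classes of smooth projective curves of genus $g$ over $K$ with good reduction outside $S$.
\item Let $V$ be a closed subvariety of a torsor under an abelian variety over $K$. If $V_{\Qbar}$ contains no translate of a non-zero abelian subvariety, then $V(K)$ is finite. In particular, a curve of genus at least $2$ has finitely many $K$-points.
\end{enumerate}
\end{theorem}

\subsection{Good models and twists}
\begin{definition}\label{def:good}
Let $X$ be a canonically polarised surface over $K$, and let $\OO_v\subset K$ be the valuation ring of a finite place $v$. A \emph{good model} of $X$ at $v$ is a smooth projective $\OO_v$-scheme $\mathcal X$ with generic fibre $X$ and with $\omega_{\mathcal X/\OO_v}$ relatively ample. We say that $X$ has \emph{good reduction outside $S$} if it has a good model at each $v\notin S$.
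\end{definition}

Fix $c_1^2$. Let $\mathcal S$ be the set of $K$-isomorphism classes of canonically polarised surfaces $X$ over $K$ with $K_X^2=c_1^2$ and good reduction outside $S$. Let $N\geq2$ be a bound for the orders of the groups $\Aut X_{\Qbar}$, and let $S'$ be the union of $S$ with the places of residue characteristic at most $N$. Our treatment of twists follows that of Javanpeykar and Loughran for complete intersections \cite[\S4.3]{JL17}.

\begin{lemma}\label{lem:isom}
There is a finite Galois extension $K_1/K$ such that, for all $X,X'\in\mathcal S$, every isomorphism $X_{\Qbar}\to X'_{\Qbar}$ is defined over $K_1$. In particular, only finitely many elements of $\mathcal S$ lie in a given $\Qbar$-isomorphism class.
\end{lemma}
\begin{proof}
Assume that $X_{\Qbar}\cong X'_{\Qbar}$, and let $\mathcal X,\mathcal X'$ be good models at a place $v\notin S'$. Their special fibres are not ruled. By the theorem of Matsusaka and Mumford \cite[Thm.~2]{MM}, an isomorphism of generic fibres therefore extends to the models, also after any extension of discrete valuation rings. Hence $\Isom(\mathcal X,\mathcal X')$ is proper over $\OO_v$. A pluricanonical embedding shows that it is affine, so it is finite.

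Let $I$ be the schematic closure of its generic fibre. If $\mathcal X'=\mathcal X$, then $I$ is a finite flat group scheme of order invertible in $\OO_v$, so it is \'etale. In general the two models become isomorphic after a faithfully flat extension of $\OO_v$, so $I$ is again \'etale. Thus every isomorphism is defined over an extension of degree at most $N$ which is unramified outside $S'$, and Hermite--Minkowski gives $K_1$. The last assertion follows because $\HH^1(\Gal(K_1/K),\Aut X_{K_1})$ is finite.
\end{proof}

\subsection{The quotient and the main component}
\begin{proposition}\label{prop:field}
There is a finite extension $K_2/K_1$ with the following properties. Let $X\in\mathcal S$, and let $\sigma$ be an admissible involution of $X_{\Qbar}$. Then $\sigma$, $Y$ and $C$ are defined over $K_2$, and:
\begin{enumerate}
\item $C$ has good reduction at the places not above $S'$.
\item $\Gal(\Qbar/K_2)$ acts trivially on $\Num Y_{\Qbar}$.
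\item Every irreducible curve of negative self-intersection on $Y_{\Qbar}$ is defined over $K_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:isom}, $\sigma$ and $Y$ are defined over $K_1$. So is $C$, as the unique component of $B$ with positive self-intersection. At a place of $K_1$ not above $S'$, the involution extends to a good model. Its fixed scheme there is proper, and it is smooth because $2$ is invertible \cite[Prop.~3.4]{Edi}. One connected component of this scheme is a model of $C$, which proves (1). We also see that the Galois action on the $k$ isolated fixed points is unramified.

Pull-back to $\widetilde X$ gives a Galois equivariant injection
$$\Num(Y_{\Qbar})\otimes\QQ_2\hookrightarrow\HH^2(X_{\Qbar},\QQ_2(1))\oplus\QQ_2^k,$$
where the last summand is the permutation module on the isolated fixed points. By smooth proper base change, $\Num Y_{\Qbar}$ is thus unramified outside $S'$. The Galois group acts on it through a finite subgroup of $\mathrm{GL}_{\rho(Y)}(\ZZ)$, and such subgroups have bounded order. Hermite--Minkowski now gives (2). Finally (3) follows from (2), since an irreducible curve of negative self-intersection is the only irreducible curve in its numerical class.
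\end{proof}

\section{The Shafarevich conjecture below the Castelnuovo line}\label{sec:shaf}
We now use Faltings's theorems to supply the finite sets required in Section \ref{sec:torelli}.

\subsection{Rational divisors in fibres}
Let $C$ be a smooth projective curve over $K$ and let $\varphi:C_{\Qbar}\to Z$ be a finite morphism of smooth projective curves. Define $T(\varphi)\subset Z$ to consist of the branch points of $\varphi$, together with the points whose fibre has a non-empty proper subset stable under $\Gal(\Qbar/K)$. This set depends only on $C$ and $\varphi$.

\begin{lemma}\label{lem:T}
Suppose that $C_{\Qbar}$ lies on a smooth projective surface $Y$ with $C^2>0$, and that $\varphi$ is the restriction of a ruling $Y\to Z$. Put $m=\deg\varphi$. Then $T(\varphi)$ is finite in each of the following cases.
\begin{enumerate}
\item $Z$ has genus at least $1$.
\item $Z=\PP^1$, $C^2>9m$ and $h^0(C_{\Qbar},\varphi^*\OO(1))=2$.
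\end{enumerate}
\end{lemma}
\begin{proof}
For $0<e<m$, let $V_e\subset\Sym^eC_{\Qbar}$ be the curve of effective divisors of degree $e$ which are contained in a fibre of $\varphi$. We must show that $V_e$ contains finitely many $K$-points of $\Sym^eC$.

In case (1), suppose that some component of $V_e$ contains infinitely many. It is then defined over $K$, and by Theorem \ref{thm:faltings} its normalisation $Z'$ has genus at most $1$. The natural map $Z'\to Z$ is finite, hence \'etale by the Riemann--Hurwitz formula. So $C\times_ZZ'$ is a smooth curve. It contains the tautological divisor, which has degree $e<m$ over $Z'$, and it is therefore disconnected. As $Y\times_ZZ'\to Y$ is \'etale, each connected component of this curve has positive self-intersection. This contradicts the Hodge index theorem.

In case (2), the complete linear system $|\varphi^*\OO(1)|$ is a pencil without base points. Every divisor in $V_e$ thus has $h^0=1$, so $V_e$ maps injectively to $W_e(C_{\Qbar})$. The set $W_e(C)(K)$ is finite by Lemma \ref{lem:SV} and Theorem \ref{thm:faltings}.
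\end{proof}

\subsection{Surfaces with an admissible involution}
\begin{theorem}\label{thm:general}
Fix $c_1^2$. There are finitely many $K$-isomorphism classes of canonically polarised surfaces $X$ over $K$ with $K_X^2=c_1^2$ and good reduction outside $S$, such that $X_{\Qbar}$ has an admissible involution.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:isom} it suffices to count $\Qbar$-isomorphism classes. We extend scalars to the field $K_2$ of Proposition \ref{prop:field}, which we rename $K$. Choose an admissible involution for each $X$. The main components have bounded genus at least $2$, and good reduction outside a fixed finite set. By Theorem \ref{thm:faltings}, we may assume that they are all identified over $K$ with a single curve $C$. Recall from Section \ref{sec:maincomp} that $\rho(Y)$ and $C^2$ are bounded.

We first show that there are finitely many possibilities for a suitable morphism from $C_{\Qbar}$, up to isomorphisms of its target.

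If $Y$ is irrational, let $\varphi:C_{\Qbar}\to Z$ be the restriction of the ruling. Its degree is bounded. The function field of a curve has only finitely many subfields of positive genus and bounded index \cite{Kan}, so there are finitely many $\varphi$.

If $Y$ is rational, choose $A$ as in Proposition \ref{prop:complete} and put $a=C\cdot A$. Then $a<C^2/9$ is bounded. The class $A$ is Galois invariant, so $A|_C$ lies in $W_a(C)(K)$. This set is finite by Lemma \ref{lem:SV} and Theorem \ref{thm:faltings}. The morphism defined by $|A|$ restricts on $C_{\Qbar}$ to the one defined by the complete linear system of $A|_C$. So there are finitely many possibilities for this restriction, which is a morphism $\varphi:C_{\Qbar}\to\PP^1$ or $\nu:C_{\Qbar}\to\PP^2$.

We may therefore fix $\varphi$ or $\nu$. In the first case $T(\varphi)$ is finite, by Lemma \ref{lem:T}. Suppose that $C$ meets two components of a fibre of $Y$ over a point $z$ which is not a branch point. Let $\Gamma$ be one of them. Then $\Gamma^2<0$, so $\Gamma$ is defined over $K$. Hence $\Gamma\cap C$ is a non-empty proper Galois stable subset of $\varphi^{-1}(z)$, and $z\in T(\varphi)$. We conclude by Theorem \ref{thm:torelli} with $T=T(\varphi)$.

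In the second case, $\nu$ is birational onto its image because $C^2>0$. Let $\Sigma$ be the union of $C(K)$ with the fibres of $\nu$ which contain more than one point. This is a finite set. Let $\Gamma$ be an irreducible curve contracted by $Y\to\PP^2$. It is defined over $K$, so $\Gamma\cap C$ is a Galois stable subset of a fibre of $\nu$. Thus $\Gamma\cap C\subset\Sigma$, and we conclude by Lemma \ref{lem:recover}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:slope}}
Theorem \ref{thm:slope} follows from Theorem \ref{thm:general} and parts (1) and (2) of Proposition \ref{prop:adm}.

For Theorem \ref{thm:main} we use the following result of Beauville \cite[Thm.~5.5]{Bea}: if a minimal complex surface of general type satisfies $c_1^2<3p_g-7$, then its canonical map has degree $2$ onto a ruled surface. Let $X$ be canonically polarised with $K_X^2<3\chi-10$. Beauville's theorem applies, because $\chi\leq p_g+1$. The covering involution $\sigma$ of the canonical map is biregular, as $X$ is minimal. If the quotient is irrational, then $\sigma$ is admissible by part (1) of Proposition \ref{prop:adm}, since $K_X^2<4\chi$. If the quotient is rational, then $\sigma$ is admissible by part (3). Theorem \ref{thm:general} completes the proof. \qed

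\end{document}
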